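\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\newtheorem{lem}{Lemma}[section]
\newtheorem{thm}[lem]{Theorem}
\newtheorem{prop}[lem]{Proposition}
\newtheorem{cor}[lem]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[lem]{Definition}
\numberwithin{equation}{section}

\DeclareMathOperator{\Pack}{Pack}
\DeclareMathOperator{\Dir}{Dir}
\DeclareMathOperator{\Int}{Int}
\DeclareMathOperator{\len}{len}
\def\C{\mathbb{C}}
\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\CP{\mathbb{CP}}
\def\w{\omega}
\def\eps{\epsilon}
\def\la{\langle}
\def\ra{\rangle}

\begin{document}

\title{Non-isotopic ball packings of convex domains in dimension four}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that McDuff's uniqueness theorem for symplectic ball packings of the round four-ball does not extend to convex domains. There are smooth strongly convex domains in $\R^4$, arbitrarily $C^\infty$-close to the round ball, with infinitely many packings by two balls of one fixed size, no two of which are isotopic or related by a symplectomorphism. We also prove that every concave toric domain other than an ellipsoid has a disconnected space of ball packings. For the Lagrangian bidisk two equal balls suffice.
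\end{abstract}

\section{Introduction}

Let $B(\lambda)=\{\xi\in\C^2:\pi|\xi|^2\le\lambda\}$. For an open set $X\subset\C^2$, let $\Pack(\lambda_1,\dots,\lambda_k;X)$ be the space of symplectic embeddings
\[
B(\lambda_1)\sqcup\dots\sqcup B(\lambda_k)\longrightarrow X
\]
with the $C^\infty$ topology. Two packings are \emph{isotopic} if they lie in the same component. Following her work on one ball \cite{Mc91} and Biran's on up to six \cite{Bi96}, McDuff \cite{Mc98} proved that all these spaces are connected when $X$ is a round open ball. Her inflation method extends to ellipsoids and to toric domains with convex moment image \cite{Mc09,MO15,CG19}. Some hypothesis on $X$ is needed, since the camel theorem \cite{MT93} gives non-isotopic balls in a star-shaped domain. See \cite{Sc18} for a survey.

This paper concerns the question of whether convexity of $X$ is a sufficient hypothesis. Non-isotopic embeddings into convex domains are known for polydisks and other toric domains, by work of Floer--Hofer--Wysocki \cite{FHW94}, Gutt--Usher \cite{GU19} and, recently, Coyne \cite{Co26}. To our knowledge there has been no example in $\R^4$ with a union of balls as the source. Our first result answers the question in the negative. A domain is \emph{strongly convex} if it is bounded and has smooth boundary with positive definite second fundamental form.

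\begin{thm}\label{t:round}
There are strongly convex domains $X\subset\C^2$, arbitrarily $C^\infty$-close to $\Int B(1)$, for which $\Pack(\frac12,\frac12;X)$ has infinitely many components. Moreover this space contains an infinite sequence of packings such that no symplectomorphism of $X$ takes the image of one to the image of another.
\end{thm}

\noindent
The symplectomorphisms here need not have compact support or extend to the boundary.

Next we turn to toric domains. Let $\mu(z,w)=(\pi|z|^2,\pi|w|^2)$. A \emph{concave toric domain} is an open set $X_\Omega=\mu^{-1}(\Omega)$, where
\begin{equation}\label{e:Omega}
\Omega=\{(x,y):0\le x<a,\ 0\le y<g(x)\}
\end{equation}
and $g:[0,a]\to[0,b]$ is a convex decreasing homeomorphism. It is an ellipsoid when $g$ is linear. The word ``concave'' refers to $\Omega$, and many of these domains are convex subsets of $\R^4$.

\begin{thm}\label{t:concave}
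If $g$ is not linear, then $\Pack(\lambda_1,\dots,\lambda_k;X_\Omega)$ is disconnected for some $k$ and some $\lambda_1,\dots,\lambda_k$.
\end{thm}

\noindent
So among concave toric domains, connectedness holds in no case beyond the ellipsoids. Taking $\Omega=\{x/a+y/b+\tau xy<1\}$ with $\tau>0$ small gives the following consequence.

\begin{cor}
Every ellipsoid in $\R^4$ is a $C^\infty$-limit of strongly convex domains with real algebraic boundary, each having a disconnected space of ball packings.
\end{cor}

The number of balls in Theorem~\ref{t:concave} depends on $\Omega$, but often two equal balls are enough. For $m,n\ge0$ put
\[
[m,n]=\min_{0\le x\le a}\big(mx+ng(x)\big).
\]

\begin{thm}\label{t:two}
Let $X_\Omega$ be a concave toric domain. If
\[
[1,1]<2r<\min\big([1,2],[2,1]\big),
\]
then $\Pack(r,r;X_\Omega)$ is disconnected.
\end{thm}

\noindent
Such $r$ exist whenever $[1,1]<\min(a,b)$. This covers the convex domains $\{|z|^p+|w|^p<1\}$ with $1\le p<2$. It also covers the Lagrangian bidisk
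\[
P_L=\{\xi\in\C^2:|\mathrm{Re}\,\xi|<1,\ |\mathrm{Im}\,\xi|<1\}.
\]

\begin{cor}\label{c:bidisk}
$\Pack(r,r;P_L)$ is disconnected for $2<r<\frac{3\sqrt3}{2}$.
\end{cor}

All our examples use at least two balls, and we do not decide whether embeddings of a single ball into a convex domain of $\R^4$ are unique up to isotopy. We also obtain only lower bounds on the number of components.

The proofs refine Gromov's two-ball argument \cite{Gr85}. We compactify $X$ and follow the point at which a holomorphic sphere through the balls meets a divisor at infinity. If the packing is tight, the sphere has little area left to spend outside $X$. We find circles in the divisor that it cannot reach with so little area, and the side of such a circle on which it passes is an isotopy invariant.

The paper is organized as follows. Section~\ref{s:two} defines the invariant for two balls and proves Theorem~\ref{t:round}. In Section~\ref{s:cap} we use symplectic cutting to turn the complement of a concave toric domain into a closed toric surface, where areas can be read off from Newton polygons. This gives Theorem~\ref{t:two}. In Section~\ref{s:many} we replace lines by exceptional spheres and prove Theorem~\ref{t:concave}.

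\section{Packings by two balls}\label{s:two}

All almost complex structures in this paper are compatible with the symplectic form. Recall that polar decomposition turns a Riemannian metric into a compatible structure, and that it returns $J$ wherever the metric is $\w(\cdot,J\cdot)$. In particular the compatible structures that agree with a given one on a closed set form a path connected space. Recall also that an isotopy of ball packings of $X$ is induced by a Hamiltonian isotopy with compact support in $X$.

\subsection{The directions of a packing}

Let $X$ be an open set whose closure lies in $\Int B(R)$. Give $\CP^2$ the Fubini--Study form for which lines have area $R$. The map
\[
\xi\longmapsto\big[\sqrt{R/\pi-|\xi|^2}:\xi\big]
\]
identifies $\Int B(R)$ symplectically with the complement of the line at infinity $\ell$. A point $p\in\ell$ is a complex line through the origin of $\C^2$, and we write $\bar p\subset\CP^2$ for the corresponding projective line.

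Fix a \emph{reference structure} $J_0$ on $\CP^2$ for which $\ell$ is holomorphic. Call $J$ \emph{admissible} for $\phi\in\Pack(\lambda_1,\lambda_2;X)$ if $J=J_0$ outside $X$ and $J=\phi_*i$ on the image of $\phi$. By Gromov's theorem \cite{Gr85,MS12}, two distinct points of $\CP^2$ lie on a unique $J$-holomorphic sphere in the class of a line. This sphere is embedded and depends continuously on $J$. Let $C(\phi,J)$ be the sphere through the centers of the two balls. By positivity of intersections it meets $\ell$ in exactly one point.

\begin{defn}
The \emph{set of directions} $\Dir(\phi)\subset\ell$ consists of the points $C(\phi,J)\cap\ell$, where $J$ ranges over the structures admissible for $\phi$.

We say that $\phi$ is \emph{aligned} with $p\in\ell$ if, in unitary coordinates on the target for which $p=\{w=0\}$, both balls are embedded by maps of the form $(z,w)\mapsto(\sigma(z),w)$.
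\end{defn}

\begin{lem}\label{l:dir}
Let $\phi\in\Pack(\lambda_1,\lambda_2;X)$.
\begin{enumerate}[(1)]
\item $\Dir(\phi)$ is nonempty and connected. It depends only on the isotopy class of $\phi$, and not on the order of the balls.
\item If $\phi$ extends to a packing $\hat\phi$ of $X$ by two larger balls, then $\Dir(\hat\phi)\subset\Dir(\phi)$.
\item If $\phi$ is aligned with $p$ and $\bar p$ is $J_0$-holomorphic, then $p\in\Dir(\phi)$.
\item For admissible $J$, the area of $C(\phi,J)\setminus X$ is less than $R-\lambda_1-\lambda_2$.
\end{enumerate}
\end{lem}

\begin{proof}
The admissible structures form a nonempty path connected space, and $\Dir(\phi)$ is a continuous image of it. If $\psi$ is a symplectomorphism with compact support in $X$, then $\psi_*J$ is admissible for $\psi\phi$, and $C(\psi\phi,\psi_*J)=\psi(C(\phi,J))$ meets $\ell$ in the same point as before. This proves (1). For (2), a structure admissible for $\hat\phi$ is admissible for $\phi$, and the centers are the same.

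For (3), choose a metric that equals $\w(\cdot,J_0\cdot)$ outside $X$, equals the push-forward of the Euclidean metric on the balls, and makes $T\bar p$ orthogonal to its symplectic complement. The last condition is convex and holds for both prescribed metrics, so a partition of unity produces such a metric. The associated $J$ is admissible and preserves $T\bar p$. Since $\bar p$ contains both centers, it is $C(\phi,J)$.

For (4), Lelong's inequality says that a holomorphic curve passing through the center of $B(\lambda)$, and properly contained in it, has area at least $\lambda$. The sphere $C(\phi,J)$ is connected, so it also has a nonempty open part in $X$ outside both balls. Its total area is $R$.
\end{proof}

Aligned packings are supplied by a standard construction; compare Traynor \cite{Tr95} and Schlenk \cite{Sc05}.

\begin{lem}\label{l:aligned}
If $2r<u$, then the ellipsoid $\{\pi|z|^2+2\pi|w|^2<u\}$ has a packing by two copies of $B(r)$ that is aligned with $\{w=0\}$.
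\end{lem}

\begin{proof}
Fix $0<\eps<u-2r$. The coordinates $(\pi|z|^2,\arg z/2\pi)$ identify the open upper half-plane symplectically with $(0,\infty)\times(0,\frac12)$. Choose a smooth family of strictly nested discs of areas $s\in(0,r]$, round and concentric for small $s$, such that the disc of area $s$ lies in $(0,2s+\eps)\times(0,\frac12)$. There is an area preserving embedding $\sigma$ of $\{\pi|z|^2\le r\}$ that takes the concentric discs to this family \cite[Section 3.1]{Sc05}. It has image in the upper half-plane and satisfies $\pi|\sigma(z)|^2\le2\pi|z|^2+\eps$. The two maps $(z,w)\mapsto(\pm\sigma(z),w)$ have disjoint images, and they send $B(r)$ into $\{\pi|z|^2+2\pi|w|^2\le2r+\eps\}$.
\end{proof}

\subsection{Cylinders and balls at infinity}

For the rest of this section $J_0$ is the standard complex structure of $\CP^2$. Represent $p\in\ell$ by a unit vector and put
\[
s_X(p)=\sup_{\xi\in X}\pi|\la\xi,p\ra|^2 .
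\]
This is the capacity of the smallest centered round cylinder over the line $p$ whose closure contains $X$. The complement of this cylinder in $\CP^2$ is a ball centered at $p$, which leads to the following restriction.

\begin{prop}\label{p:shadow}
If $\phi\in\Pack(\lambda_1,\lambda_2;X)$, then $s_X>\lambda_1+\lambda_2$ on $\Dir(\phi)$.
\end{prop}

\begin{proof}
Suppose $C=C(\phi,J)$ meets $\ell$ at $p$. In a standard affine chart $\zeta\in\C^2$ centered at $p$, the function $\pi|\la\xi,p\ra|^2$ becomes $R/(1+|\zeta|^2)$. Define $\rho_0$ by $R/(1+\rho_0^2)=s_X(p)$. Then $\{|\zeta|<\rho_0\}$ is disjoint from $X$, so in this ball $C$ is an ordinary complex curve through the origin.

The Fubini--Study form has potential $\frac R\pi\log(1+|\zeta|^2)$, in the normalization where $\w_{std}$ has potential $|\zeta|^2$. Stokes' theorem and Lelong's inequality therefore give, for almost every $\rho<\rho_0$,
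\[
\int_{C\cap\{|\zeta|<\rho\}}\w=\frac{R}{\pi(1+\rho^2)}\int_{C\cap\{|\zeta|<\rho\}}\w_{std}\ \ge\ \frac{R\rho^2}{1+\rho^2}.
\]
Letting $\rho\to\rho_0$, we see that $C\setminus X$ has area at least $R-s_X(p)$. Now apply Lemma~\ref{l:dir}(4).
\end{proof}

\subsection{Proof of Theorem~\ref{t:round}}

\begin{proof}[Proof of Theorem~\ref{t:round}]
Give $\ell$ the round metric whose distance function $d\le\pi/2$ satisfies $\cos d(p,q)=|\la p,q\ra|$. Choose pairwise disjoint closed discs $\Delta_j\subset\ell$, $j\ge1$, with centers $p_j$ and radii $2\rho_j$. Let $\chi_j:\ell\to[0,1]$ be smooth and supported within distance $\rho_j$ of $p_j$, with $\chi_j(p_j)=1$. Choose $\delta_j>0$ so small that
\begin{equation}\label{e:delta}
(1+\delta_j)\cos^2\rho_j\le1,\qquad \delta_{j+1}\le\delta_j/2,
\end{equation}
and so that $f=1+\sum_j\delta_j\chi_j$ is smooth with Hessian of norm at most $\frac14$. Put
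\[
X=\{0\}\cup\{\xi\ne0:\pi|\xi|^2<f([\xi])\}.
\]
These conditions persist if all the $\delta_j$ are multiplied by a common small factor. So we can make $X$ as $C^\infty$-close to $\Int B(1)$ as we like, and in particular strongly convex.

We have $s_X(p)=\max_q f(q)\cos^2d(p,q)$. If $p\notin\Int\Delta_j$, then by \eqref{e:delta} the points $q$ in the support of $\chi_j$ contribute at most $1$ to this maximum. Hence
\begin{equation}\label{e:sX}
\{s_X>1\}\subset\bigsqcup_j\Int\Delta_j,\qquad s_X\le1+\delta_j\ \text{ on }\Delta_j.
\end{equation}

We now build a packing for each $j$. Since $p_j$ is a critical point of $f$, for $d=d(p_j,q)$ we have
\[
f(q)\ \ge\ f(p_j)-\frac{d^2}{8}\ \ge\ f(p_j)-\frac{\sin^2d}{2}\ \ge\ \frac{f(p_j)}{1+\sin^2d}.
\]
In unitary coordinates with $p_j=\{w=0\}$, this says that $X$ contains the ellipsoid $\{\pi|z|^2+2\pi|w|^2<1+\delta_j\}$. By Lemma~\ref{l:aligned} there is $\hat\phi_j\in\Pack(r_j,r_j;X)$ aligned with $p_j$, where $2r_j=1+\delta_j/2$. Let $\phi_j\in\Pack(\frac12,\frac12;X)$ be its restriction.

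By Lemma~\ref{l:dir} the set $\Dir(\phi_j)$ is connected and contains $p_j$. By Proposition~\ref{p:shadow} and \eqref{e:sX} it therefore lies in $\Delta_j$. So the $\phi_j$ are pairwise non-isotopic.

Finally, suppose that a symplectomorphism $\psi$ of $X$ takes the image of $\phi_i$ to that of $\phi_j$, with $i\neq j$. Replacing $\psi$ by its inverse if necessary, assume $i<j$. The interior of each ball of $\hat\phi_j$ contains one ball of $\phi_j$ and one ball of $\psi\phi_i$. The space of embeddings of a closed four-ball into an open one is connected \cite{Mc91}, so $\psi\phi_i$ is isotopic to $\phi_j$ up to the order of the balls. Thus
\[
\Dir(\psi\hat\phi_i)\subset\Dir(\psi\phi_i)=\Dir(\phi_j)\subset\Delta_j.
\]
Proposition~\ref{p:shadow}, applied to $\psi\hat\phi_i$, and \eqref{e:sX} give $1+\delta_i/2<1+\delta_j$. This contradicts \eqref{e:delta}.
\end{proof}

\section{Curves in the complement of a concave toric domain}\label{s:cap}

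From now on $\Omega$ is as in \eqref{e:Omega} and $g$ is not linear. For $v=(m,n)$ we write $[v]=[m,n]$. We always have $[v]\le\min(ma,nb)$, and every point of the quadrant with $mx+ny<[v]$ lies in $\Omega$.

Round cylinders give little information when $\Omega$ reaches far out along the axes. The goal of this section is Proposition~\ref{p:cap}, which takes the place of the ball at infinity.

\subsection{Choosing a slope}

\begin{lem}\label{l:slope}
There is a vector $v=(m,n)$ of coprime positive integers such that
\begin{enumerate}[(1)]
\item $[v]<\min(ma,nb)$, and
\item $ib+ja\le[v]$ for all integers $i,j\ge0$ with $mi+nj<mn$.
\end{enumerate}
If $[1,1]<\min(a,b)$, one can take $v=(1,1)$.
\end{lem}

\begin{proof}
Consider pairs of nonnegative integer vectors $v^\pm=(m^\pm,n^\pm)$ with
\begin{equation}\label{e:farey}
m^-n^+-n^-m^+=1,\qquad [v^-]=n^-b,\qquad [v^+]=m^+a.
\end{equation}
Start with $v^-=(1,0)$ and $v^+=(0,1)$. Given such a pair, put $v=(m,n)=v^-+v^+$. If $v$ satisfies (1), stop. Otherwise replace $v^-$ by $v$ if $[v]=nb$, and replace $v^+$ by $v$ if not. This preserves \eqref{e:farey}.

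The process stops. Indeed $[b,a]<ab$ because $g$ is not linear, so by continuity some positive integer vector $v_*$ satisfies (1). The condition $[m,n]=nb$ persists when $n/m$ decreases, and the condition $[m,n]=ma$ persists when $n/m$ increases. So at every stage $v_*$ lies strictly between $v^-$ and $v^+$. It is then a combination of them with positive integer coefficients, which bounds the entries of $v^-+v^+$.

It remains to check (2) for the final $v$. The points $(i,j)$ in question are the lattice points of the triangle
\begin{equation}\label{e:K}
K=\mathrm{conv}\{(0,0),(n,0),(0,m)\}
\end{equation}
other than $(n,0)$ and $(0,m)$. At these three vertices $\la v^-,\cdot\ra$ takes the values $0$, $n^-m+1$ and $n^-m$. Its maximum on $K$ is attained only at $(n,0)$, so by integrality
\[
\la v^-,(i,j)\ra\le n^-m=\la v^-,(n^-,m^+)\ra.
\]
In the same way $\la v^+,(i,j)\ra\le m^+n=\la v^+,(n^-,m^+)\ra$. From \eqref{e:farey} we get $n^-b\le m^-a$ and $m^+a\le n^+b$, so $(b,a)$ is a nonnegative combination of $v^-$ and $v^+$. Therefore
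\[
ib+ja\le n^-b+m^+a=[v^-]+[v^+]\le[v].\qedhere
\]
\end{proof}

Fix such a vector $v=(m,n)$. Put $c=[v]$, and let $K$ be the triangle \eqref{e:K}.

\subsection{Compactifying and cutting}

The toric manifold of a Delzant polygon $P$ is obtained from $P\times T^2$ by a symplectic cut \cite{Le95} along each edge. So if two polygons agree on a relatively open set, their manifolds are canonically identified over that set. Each such manifold has a $T^2$-invariant compatible complex structure making it a smooth projective toric surface \cite{De88}. We refer to \cite{Fu93} for divisors on toric surfaces.

For an edge $e$, let $D_e$ be the corresponding divisor, $\nu_e$ the primitive outward normal, and $\len(e)=\w(D_e)$ the lattice length. The divisor $D_e$ is a fixed component of a circle subgroup, so it is holomorphic for every $T^2$-invariant almost complex structure.

Take $R$ large and start with the triangle $\{x,y\ge0,\ mx+ny\le R\}$. Resolve its two corners away from the origin by small cuts, to get a Delzant polygon $P$. Call an edge of $P$ \emph{outer} if it does not lie on an axis. We may assume that $P$ minus its outer edges contains the triangle with vertices $(0,0)$, $(2a,0)$, $(0,2b)$. Then $X_\Omega$ is an open subset of the toric manifold $M$ of $P$.

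Let $D\subset M$ be the divisor over the edge on the line $mx+ny=R$, and let $\Gamma\subset D$ be the circle over the midpoint of this edge. We will be interested in curves $Z$ such that
\begin{equation}\label{e:int}
Z\cdot D=1,\qquad Z\cdot D_e=0\ \text{ for every other outer edge }e.
\end{equation}

Next we cut $X_\Omega$ out of $M$. Fix $\eps>0$ and let $q$ be a point of the graph of $g$ with $\la v,q\ra=c$. The part of $P$ on or above the broken line through $(0,b)$, $q$, $(a,0)$ is convex and disjoint from $\Omega$. Move these three vertices slightly away from $\Omega$ to rational points, keeping the first and last on the axes, and resolve the three corners by very small cuts. The result is a Delzant polygon $P'\subset P\setminus\Omega$ that agrees with $P$ near the outer edges. Its other edges are two segments of the axes and a chain of \emph{inner} edges from $(0,b')$ to $(a',0)$. By Lemma~\ref{l:slope}(2), if the changes are small enough then
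\begin{equation}\label{e:approx}
\min_{P'}\la v,\cdot\ra\le c+\frac\eps2,\qquad ib'+ja'\le c+\frac\eps2
\end{equation}
for all integers $i,j\ge0$ with $mi+nj<mn$. Let $S$ be the K\"ahler toric surface of $P'$.

\begin{lem}\label{l:newton}
Let $Z$ be an effective divisor on $S$ that satisfies \eqref{e:int}, meets $\Gamma$, and has no inner divisor as a component. Then $\w(Z)\ge R-c-\eps/2$.
\end{lem}

\begin{proof}
For a compact convex set $N$ write $h_N(\nu)=\max_N\la\nu,\cdot\ra$. We will use the symmetry of mixed area,
\begin{equation}\label{e:mixed}
\sum_{e\subset\partial N'}h_N(\nu_e)\len(e)=\sum_{e\subset\partial N}h_{N'}(\nu_e)\len(e),
\end{equation}
for polygons with rational slopes. Here a segment counts as a polygon with two edges.

On the open orbit $(\C^*)^2\subset S$, the divisor $Z$ is cut out by a Laurent polynomial $F$. Let $N$ be its Newton polygon. Then $Z=\mathrm{div}(F)+\sum_e\alpha_eD_e$ for some integers $\alpha_e$, and
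\begin{equation}\label{e:area}
\w(Z)=\sum_e\alpha_e\len(e).
\end{equation}
The multiplicity of $D_e$ in $Z$ is $\alpha_e-h_N(\nu_e)$. So $\alpha_e\ge h_N(\nu_e)$ for all $e$, with equality for the inner edges.

List the edges that are not inner in order as $e_0,\dots,e_{s+1}$, so that $e_0$ and $e_{s+1}$ lie on the axes. For $1\le l\le s$ we have
\[
Z\cdot D_{e_l}=\alpha_{e_{l-1}}+\alpha_{e_{l+1}}+(D_{e_l}\cdot D_{e_l})\,\alpha_{e_l}.
\]
The normal fan of $P$ refines that of $K$. So if each $\alpha_e$ on the right is replaced by $h_K(\nu_e)$, the result is the lattice length of the face of $K$ with outward normal $\nu_{e_l}$. This length is $1$ for $D$ and $0$ otherwise, just as in \eqref{e:int}. After multiplying $F$ by a monomial we may assume that $\alpha_e=h_K(\nu_e)$ for $e=e_0,e_1$. By induction the same holds for all of $e_0,\dots,e_{s+1}$. The inequalities $h_N(\nu_e)\le\alpha_e$ for the two axes and for $D$ now give $N\subset K$.

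The polygon $N$ is not the single point $(n,0)$ or $(0,m)$. If it were, $Z$ would be a sum of toric divisors other than $D$, and would miss $\Gamma$. Two possibilities remain.

Suppose that $N$ contains the segment $I$ from $(n,0)$ to $(0,m)$. Then $\alpha_e\ge h_I(\nu_e)$ for all $e$. Since $I$ has lattice length one, \eqref{e:area} and \eqref{e:mixed} give
\[
\w(Z)\ge h_{P'}(v)+h_{P'}(-v)=R-\min_{P'}\la v,\cdot\ra .
\]

Otherwise $N$ contains a lattice point $(i,j)$ with $mi+nj<mn$. The edges on the axes contribute nothing to \eqref{e:area}. The outer edges contribute $R$, by \eqref{e:mixed} applied to $K$ and $P$. The sum of $\len(e)\nu_e$ over the inner edges is $-(b',a')$, and $\alpha_e\ge\la\nu_e,(i,j)\ra$. Hence
\[
\w(Z)\ge R-ib'-ja'.
\]
In both cases \eqref{e:approx} finishes the proof.
\end{proof}

\subsection{The area estimate}

By a \emph{holomorphic cycle} in a complex surface we mean a locally finite sum of closed irreducible analytic curves with positive integer coefficients. We need two theorems of Bishop \cite{Bi64}; see also \cite[\S\S15, 16, 18]{Ch89}.
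\begin{enumerate}[(B1)]
\item A sequence of holomorphic cycles with locally bounded areas has a subsequence that converges as currents to a holomorphic cycle. The supports converge locally in the Hausdorff sense.
\item If an analytic curve in the complement of a proper analytic subset has finite area, then its closure is analytic.
\end{enumerate}

\begin{prop}\label{p:cap}
For every $\eps>0$ there are a $T^2$-invariant almost complex structure $J_0$ on $M$ and an open set $O\subset M\setminus X_\Omega$ containing the outer divisors, with the following properties. The structure $J_0$ is integrable on $O$, and every holomorphic cycle in $O$ that satisfies \eqref{e:int} and meets $\Gamma$ has area at least $R-c-\eps$.
\end{prop}

\begin{proof}
Let $U\subset S$ be the complement of the inner divisors. It is equivariantly symplectomorphic to an open subset of $M\setminus X_\Omega$. Exhaust $U$ by invariant relatively compact open sets $O_1\subset O_2\subset\cdots$ containing the outer divisors.

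We claim that some $O_k$, with the complex structure of $S$, has the stated property. If not, each $O_k$ contains a cycle $Z_k$ of area less than $R-c-\eps$ that satisfies \eqref{e:int} and meets $\Gamma$. By (B1) and a diagonal argument, a subsequence converges to a holomorphic cycle in $U$. The limit has area at most $R-c-\eps$, and it meets $\Gamma$ because $\Gamma$ is compact. It satisfies \eqref{e:int}, since these numbers are integrals of Thom forms with compact support in $O_1$. By (B2) its closure is an effective divisor on $S$ with no inner component. This contradicts Lemma~\ref{l:newton}.

Take $O=O_k$ as in the claim. Extend the K\"ahler metric of $S$ from the closure of $O$ to an invariant metric on $M$, and let $J_0$ be the associated structure.
\end{proof}

\subsection{Proof of Theorem~\ref{t:two}}

\begin{proof}[Proof of Theorem~\ref{t:two}]
Since $[1,2]\le a$ and $[2,1]\le b$, the hypothesis gives $[1,1]<\min(a,b)$. So $g$ is not linear and we can take $v=(1,1)$. Then $M=\CP^2$, $D=\ell$ and $c=[1,1]$. Use as reference structure the $J_0$ of Proposition~\ref{p:cap} with $\eps=2r-c$. Comparing that proposition with Lemma~\ref{l:dir}(4), we see that $\Dir(\phi)$ misses $\Gamma$ for every $\phi\in\Pack(r,r;X_\Omega)$.

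The region $\Omega$ contains the triangles $\{x+2y<[1,2]\}$ and $\{2x+y<[2,1]\}$. So Lemma~\ref{l:aligned} gives two packings, one aligned with each coordinate axis. Both axes are $J_0$-holomorphic, and their points at infinity lie on opposite sides of $\Gamma$. By Lemma~\ref{l:dir}(1) and (3) the two packings are not isotopic.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{c:bidisk}]
Ramos \cite{Ra17} proved that $P_L$ is symplectomorphic to the concave toric domain for which the graph of $g$ is the curve
\[
\Big(2\sin\tfrac\alpha2-\alpha\cos\tfrac\alpha2,\ \ 2\sin\tfrac\alpha2+(2\pi-\alpha)\cos\tfrac\alpha2\Big),\qquad 0\le\alpha\le2\pi.
\]
On this curve $x+y$ has minimum $4$, at $\alpha=\pi$, and $x+2y$ has minimum $3\sqrt3$, at $\alpha=4\pi/3$. By symmetry $[2,1]=3\sqrt3$ as well.
\end{proof}

\section{Ball packings of concave toric domains}\label{s:many}

We keep the notation $v,c,P,M,D,\Gamma$ of Section~\ref{s:cap}. We will build two toric blow-ups of $M$, show that they come from ball packings of $X_\Omega$ of the same sizes, and distinguish them by an exceptional sphere.

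\subsection{Exceptional classes}

Let $W$ be a rational symplectic four-manifold. Call $A\in H_2(W;\Z)$ \emph{exceptional} if $A\cdot A=-1$, $c_1(A)=1$, and $A$ is represented by a smoothly embedded sphere. Such a class is represented by a symplectic sphere \cite{LL01}. Let $\mathcal J_A$ be the set of $J$ for which $A$ has an embedded $J$-holomorphic sphere. We use the following standard facts \cite{Mc90,MS12}. The set $\mathcal J_A$ is open and dense, and every path of almost complex structures can be $C^\infty$-approximated by a path in $\mathcal J_A$. For $J\in\mathcal J_A$ the sphere is unique and depends continuously on $J$.

Below, a \emph{$J$-curve} is a genus zero stable $J$-holomorphic map.

\begin{lem}\label{l:link}
Let $A$ be exceptional, let $\Delta\subset W$ be an oriented embedded closed disc, and let $J^t$, $0\le t\le1$, be a path such that no $J^t$-curve in class $A$ meets $\partial\Delta$. Suppose that for $t=0,1$ every $J^t$-curve in class $A$ has intersection number $n_t$ with $\Delta$. Then $n_0=n_1$.
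\end{lem}

\begin{proof}
By Gromov compactness the hypotheses hold for all nearby paths, with the same $n_0$ and $n_1$. So we may assume that the path lies in $\mathcal J_A$. Its spheres then form a homotopy in $W\setminus\partial\Delta$, along which the intersection number with $\Delta$ is constant.
\end{proof}

\subsection{Two toric blow-ups}

The polygon $P\cap\{mx+ny\ge c\}$ has corners at $(c/m,0)$ and $(0,c/n)$. By Lemma~\ref{l:slope}(1) both points lie in $\Omega$. Resolve these corners by cuts inside small neighborhoods whose closures lie in $\Omega$. For small $\eta>0$, move the edge on the line $mx+ny=c$ to the line
\[
mx+ny=c-\eta/3,
\]
keeping the lines of the other edges fixed. Call the resulting Delzant polygon $Q$, and call the moved edge and its divisor $G$. Let $Q_+$ and $Q_-$ be obtained from $Q$ by a corner cut of size $\eta$ at one end or the other of $G$.

Fix $\eta$ so small that these cuts are possible and lie in the neighborhoods just chosen. Then each point of the closure of $P\setminus Q_\pm$ lies in one of those neighborhoods or satisfies $mx+ny<c$. So
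\begin{equation}\label{e:inside}
\overline{P\setminus Q_\pm}\subset\Omega.
\end{equation}

Let $W$ and $W_\pm$ be the toric manifolds of $Q$ and $Q_\pm$. By \eqref{e:inside}, each of them contains a neighborhood of $M\setminus X_\Omega$. The fan of $Q$ refines that of $P$, so as a complex surface $W$ is an iterated blow-up of $M$ over the origin. Let $E_1,\dots,E_k\in H_2(W)$ be the total transforms of the exceptional curves. The manifold $W_\pm$ is a blow-up of $W$ of size $\eta$, with exceptional divisor $E_0$. Thus
\[
H_2(W_\pm)=H_2(M)\oplus\Z E_0\oplus\dots\oplus\Z E_k,
\]
where the $E_j$ are pairwise orthogonal exceptional classes. Their areas $\lambda_j=\w(E_j)$ are the same for both signs.

The next lemma converts these iterated blow-ups into packings by disjoint balls, in the manner of McDuff's treatment of ellipsoids \cite{Mc09}. It uses the Gromov--McDuff theorem \cite[Theorem 9.4.2]{MS12}, which says the following. Suppose that a connected symplectic four-manifold has no symplectic sphere of square $-1$, and that outside a compact set it is identified symplectically with the complement of a compact star-shaped set $V\subset\C^2$. Then it is symplectomorphic to $\C^2$ by a map that agrees with this identification outside any prescribed neighborhood of $V$.

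\begin{lem}\label{l:down}
There are packings $\phi_\pm\in\Pack(\lambda_0,\dots,\lambda_k;X_\Omega)$ such that the blow-up of $M$ along $\phi_\pm$ is symplectomorphic to $W_\pm$. The symplectomorphism is the identity on $M\setminus X_\Omega$, and it takes the class of the $j$th exceptional divisor to $E_j$.
\end{lem}

\begin{proof}
By \eqref{e:inside} we can choose $\theta<1$ with $\overline{P\setminus Q_\pm}\subset\theta\Omega$. The closure $V$ of $X_{\theta\Omega}$ is a compact star-shaped subset of $X_\Omega$.

Let $\Xi\subset W_\pm$ be the chain of toric divisors contracted by the holomorphic map $W_\pm\to M$. The class $E_j$ pushes forward to zero, so for the toric complex structure every curve in class $E_j$ lies in $\Xi$. Take a nearby $J\in\bigcap_j\mathcal J_{E_j}$. By Gromov compactness its spheres in the classes $E_j$ lie near $\Xi$, and hence over $\theta\Omega$. They are pairwise disjoint by positivity of intersections.

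Let $Y$ be the noncompact toric manifold whose moment image is the quadrant with $P\setminus Q_\pm$ removed. It contains these spheres, it agrees with $\C^2\setminus V$ outside a compact set, and $H_2(Y)$ has basis $E_0,\dots,E_k$. Blow the spheres down. We get a manifold $Y_0$ with $H_2(Y_0)=0$ that contains disjoint balls of capacities $\lambda_0,\dots,\lambda_k$. By the Gromov--McDuff theorem, $Y_0$ is symplectomorphic to $\C^2$ by a map that is the identity outside a compact subset of $X_\Omega$. The images of the balls form the packing $\phi_\pm$, and blowing them up again recovers $W_\pm$.
\end{proof}

\subsection{The class that separates them}

The divisors $D$ and $G$ have opposite normals $v$ and $-v$. So they are sections of a toric ruling $W\to\CP^1$. Let $\mathcal F$ denote the fiber class, as well as its pull-back to $W_\pm$. A general fiber is a sphere, invariant under the circle action with Hamiltonian $mx+ny$, that runs from $G$ to $D$. Its area is therefore $R-c+\eta/3$.

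In each of $W_+$ and $W_-$, the toric divisors other than $D$ and $G$ form two disjoint chains $\Sigma_+$ and $\Sigma_-$. We label the two sides so that $E_0$ belongs to $\Sigma_+$ in $W_+$ and to $\Sigma_-$ in $W_-$. Each chain is a fiber, so
\begin{equation}\label{e:fiber}
\mathcal F=\sum_{D_e\subset\Sigma_+}|\det(v,\nu_e)|\,[D_e]=\sum_{D_e\subset\Sigma_-}|\det(v,\nu_e)|\,[D_e],
\end{equation}
and all these coefficients are positive. The circle $\Gamma$ divides $D$ into two closed discs $D_+$ and $D_-$, labeled so that $\Sigma_+\cap D_-=\Sigma_-\cap D_+=\emptyset$.

Put $A=\mathcal F-E_0\in H_2(W_\pm)$. We have $A\cdot A=-1$ and $c_1(A)=1$, and tubing a general fiber to $-E_0$ gives a smoothly embedded sphere. So $A$ is exceptional. It satisfies \eqref{e:int}, and
\begin{equation}\label{e:areaA}
\w(A)=R-c-2\eta/3.
\end{equation}

\begin{lem}\label{l:side}
If $J$ is a $T^2$-invariant almost complex structure on $W_\pm$, then every $J$-curve in class $A$ has image in $\Sigma_\pm$.
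\end{lem}

\begin{proof}
We treat $W_+$; the other case is symmetric. All toric divisors are $J$-holomorphic. A nonconstant component $C$ of the curve cannot be contained in both chains, so \eqref{e:fiber} and positivity of intersections give $\mathcal F\cdot C\ge0$. Since $\mathcal F\cdot A=0$, every component has $\mathcal F\cdot C=0$. By \eqref{e:fiber} again, each component is either contained in $\Sigma_+$ or disjoint from it. The curve meets $\Sigma_+$ because $A\cdot E_0=1$. As it is connected, it lies in $\Sigma_+$.
\end{proof}

\subsection{Proof of Theorem~\ref{t:concave}}

\begin{proof}[Proof of Theorem~\ref{t:concave}]
Suppose that the packings $\phi_+$ and $\phi_-$ of Lemma~\ref{l:down} are isotopic. Then they differ by a symplectomorphism with compact support in $X_\Omega$. Blowing up, we get a symplectomorphism $\Phi:W_+\to W_-$ that is the identity on $M\setminus X_\Omega$ and satisfies $\Phi_*E_j=E_j$ for all $j$. The outer divisors and the $E_j$ span $H_2(W_\pm)$, and $A$ has the same intersection numbers with them for both signs. Hence $\Phi_*A=A$.

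Apply Proposition~\ref{p:cap} with $\eps=\eta/3$ to get $J_0$ and $O$. Let $\mathcal J$ be the path connected space of almost complex structures on $W_+$ that equal $J_0$ on $M\setminus X_\Omega$. For $J\in\mathcal J$, a $J$-curve in class $A$ restricts to a holomorphic cycle in $O$ that satisfies \eqref{e:int}. By \eqref{e:areaA} this cycle has area less than $R-c-\eps$. So the curve misses $\Gamma=\partial D_-$.

Choose $T^2$-invariant structures $J_\pm$ on $W_\pm$ that equal $J_0$ on $M\setminus X_\Omega$. Both $J_+$ and $\Phi^*J_-$ lie in $\mathcal J$. By Lemma~\ref{l:side}, every $J_+$-curve in class $A$ misses $D_-$, so its intersection number with $D_-$ is $0$. By the same lemma, and because $\Phi$ is the identity on $D$, every $\Phi^*J_-$-curve in class $A$ misses $D_+$. Its intersection number with $D_-$ is therefore $A\cdot D=1$. This contradicts Lemma~\ref{l:link}, applied to a path in $\mathcal J$ from $J_+$ to $\Phi^*J_-$.
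\end{proof}

\end{document}
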